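# Finite-energy instantons on Σ×ℂ and on ALG gravitational instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify finite-energy unitary instantons, in every rank, on Kähler surfaces whose ends are fibred by compact curves over a cone or a cylinder. We assume no rate of curvature decay and allow reducible limits. The instantons correspond to stable filtered bundles satisfying an algebraic complete reducibility condition at infinity. For Σ×ℂ, with Σ of any genus, this gives a precise form and a proof of the conjectured correspondence with bundles on Σ×ℙ¹, previously known in genus one. It also classifies the instantons on every ALG gravitational instanton.

## 1. Introduction

### 1.1 Previous results

An *instanton* is a unitary connection with anti-self-dual curvature $F$. Its energy is $\int|F|^2$. On a Kähler surface it is the Chern connection of a holomorphic bundle $E$ with a metric $h$ satisfying $F\wedge\omega=0$. We call such an $h$ an *instanton metric*.

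Let Σ be a compact Riemann surface. Finite-energy instantons on Σ×ℂ occur as bubbles in adiabatic limits, for example in the Atiyah–Floer conjecture [DS]. The best previous results known to me are these.

- **Genus one.** Biquard and Jardim [BJ] treated rank two under quadratic curvature decay. Mochizuki [M1] treated all finite-energy instantons. He proved $|F|=O(|w|^{-1-\epsilon})$ and a correspondence with "good" filtered bundles. His proof uses the Fourier–Mukai and Nahm transforms of the torus.
- **Higher genus.** Wehrheim [W] proved energy quantization and offered it as evidence for a conjectural correspondence with holomorphic bundles on Σ×ℙ¹. Affine vortices, the finite-dimensional analogue, were classified in [VW] when semistable points have finite stabilizers. That hypothesis corresponds to excluding reducible flat connections.
- **Cylindrical ends.** Guo [G] and Owens [O] proved correspondences on certain cylinders. There are existence theorems when the bundle at infinity is stable [SE, JW] or polystable [Z].
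- **General ends.** Mochizuki [M2] proved existence given an analytically stable reference metric, and named ALG spaces as a setting for this theorem. It does not determine which asymptotics occur.

The difficulty in higher genus is that an instanton can approach a singular point of the moduli space of flat connections at several different rates, and there are no eigenvalues with which to separate these rates.

### 1.2 Definitions

**Fibred ends.** Let $\pi:Y\to\{|t|<t_0\}$ be a smooth holomorphic family of compact connected curves, with central fibre Σ, and put $Y^*=Y\setminus\Sigma$. Identify $Y$ smoothly with Σ×disc so that the discs $\{x\}\times\text{disc}$ are holomorphic [V, Prop. 9.5]. Write $t=e^{-\zeta}$ and $\zeta=\tau+i\theta$. A Kähler form on $Y^*$ has *order* $\beta\in\mathbb Q_{\ge0}$ if
$$\omega=(1+o(1))\,\omega_\Sigma+(c+o(1))\,e^{2\beta\tau}d\tau\wedge d\theta+d\tau\wedge\eta_1+d\theta\wedge\eta_2. \tag{1}$$
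Here $\omega_\Sigma$ is an area form, $c>0$, and the $\eta_j$ are one-forms along Σ of size $O(e^{-\epsilon\tau})$. We also require all derivatives of ω to be bounded for $g_\Sigma+e^{2\beta\tau}|d\zeta|^2$.

A *fibred end* is a quotient $Y^*/\Gamma$, where the finite group Γ acts holomorphically on $Y$, preserves ω, and acts faithfully by rotations on $t$. Throughout, $X$ is a connected noncompact Kähler surface which, outside a compact set, is a finite union of fibred ends. For Σ×ℂ we have $t=1/w$ and $\beta=1$.

**Filtered bundles.** A *filtered extension* of $E$ at an end is a Γ-invariant family of extensions $\mathcal P_bE$ to $Y$, for $b\in\mathbb R$, which locally along Σ has the form
$$\mathcal P_bE=\bigoplus_l\mathcal O_Y\,t^{\lceil b_l-b\rceil}s_l$$
for a frame $(s_l)$ of $E$ and real weights $b_l$. Put $\operatorname{Gr}E=\bigoplus_{-1<b\le0}\mathcal P_bE/\mathcal P_{<b}E$. A *filtered bundle* is a holomorphic bundle on $X$ with a filtered extension at each end.

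Let $d(h,h')$ be the operator norm of $\log(h^{-1}h')$. A metric is *adapted* if, locally along Σ, its distance from the metric making $(|t|^{b_l}s_l)$ orthonormal is $o(\tau)$. An adapted metric determines the filtration by growth rates.

**Goodness.** Let $\Lambda=\mathbb C[t^c:c\in\mathbb R_{\ge0}]$. The frames $(t^{b_l}s_l)$ have transition matrices over $\mathcal O_Y\otimes_{\mathbb C[t]}\Lambda$. Reducing modulo $t^a$, for $a>0$, gives a vector bundle $\mathcal E_a$ on a nilpotent thickening of Σ. Its restriction to Σ is $\operatorname{Gr}E$. A *subbundle* of $\mathcal E_a$ is a subsheaf that is locally a direct summand. Its degree is the degree of its restriction to Σ.

> A filtered extension is **good** if $\operatorname{Gr}E$ is semistable of degree zero and, for every $0<a\le\beta$, every degree zero subbundle of $\mathcal E_a$ is a global direct summand.

**Stability.** Let $L$ be a filtered line bundle of degree zero on the fibres of the ends. Choose a metric which at each end is $|t|^{-2b}$ times a smooth, fibrewise flat metric on $\mathcal P_bL$, where $b$ is a weight. Put $\deg L=\frac1{2\pi}\int_X iF\wedge\omega$. By Stokes' theorem this is independent of the choice. On Σ×ℂ it is the area of Σ times the parabolic degree on $\{x\}\times\mathbb P^1$.

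A saturated subsheaf $S\subset E$ is *admissible* if, at each end, it has fibre degree zero and extends to a coherent subsheaf of $\mathcal P_0E$. Give $\det S\subset\bigwedge^{\operatorname{rk}S}E$ the induced filtration and put $\deg S=\deg\det S$. A good filtered bundle of degree zero is *stable* if $\deg S<0$ for all admissible $S\ne0,E$. On Σ×ℂ this is the type of stability used in [BJ, M1].

### 1.3 New results

**Theorem A.**

1. *For a finite-energy instanton on a fibred end, the restrictions to the fibres converge modulo gauge to a flat connection. The metric is adapted to a unique filtered extension, and this extension is good. The energy in $\{\tau\ge T\}$ is $O(e^{-\epsilon T})$ if $\beta>0$, and $O(T^{-3}\log^2T)$ if $\beta=0$.*
2. *This construction is a bijection from gauge equivalence classes of irreducible finite-energy instantons on $X$ to isomorphism classes of stable good filtered bundles of degree zero.*

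Every instanton is a direct sum of irreducible ones, so this is a complete classification.

**Theorem B.** *For any genus and any compact structure group, a finite-energy instanton on $\Sigma\times\{|w|>R\}$ satisfies $|F|=O(|w|^{-1-\epsilon})$ for some $\epsilon>0$.*

**Corollary C.** *Theorem A holds on every ALG gravitational instanton, in the complex structure in which it is elliptically fibred.*

In particular, the holomorphic bundle underlying any finite-energy instanton on Σ×ℂ extends to Σ×ℙ¹. The proof identifies $\operatorname{Gr}E$ with the flat limit when $\beta>0$. If this limit is irreducible, there is one weight modulo ℤ, fixed by $\deg E=0$, and goodness and stability are automatic. Hence:

> Finite-energy instantons on Σ×ℂ with irreducible limit correspond bijectively to bundles on Σ×ℙ¹ that are stable of degree zero on Σ×{∞}, modulo twisting by $\mathcal O_{\mathbb P^1}(1)$.

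For reducible limits the filtration matters. Let $\eta_1,\eta_2$ be orthonormal harmonic $(0,1)$-forms, and consider $\bar\partial+\begin{pmatrix}0&\eta_1\\ t\eta_2&0\end{pmatrix}$. The trivial filtration is not good. With weights $\pm\frac14$ the matrix becomes $t^{1/2}\begin{pmatrix}0&\eta_1\\ \eta_2&0\end{pmatrix}$, which is good by Proposition 4.2. This leading term is irreducible, which cannot happen in genus one.

I do not prove the sharper pointwise bound that [M1] gives in genus one for the fibre component of $F$. Ends with degenerating fibres, such as ALG\* and ALH\*, are not covered.

**Method.** We apply Luna slices [L] repeatedly, in the spirit of Kirwan's partial desingularization [Ki]. At each stage, solutions of a linear vortex equation lift to approximate instantons. The maximum principle forces the true instanton to follow them, and Liouville's theorem then identifies the next term of its expansion. This replaces Simpson's main estimate [S], on which [M1] relies.

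## 2. Conventions and standard tools

In §§2–6 we work on one $Y^*$, rescale so that $c=1$, and discard bounded ranges of τ freely. The constants $C,\epsilon>0$ may change. A *cover* is the base change by $t^{1/N}$. We keep the coordinate ζ, so θ has period $2\pi N$. We always choose $N$ so that $t^\beta$ and the other rational powers in use are single-valued. Covers do not change $\mathcal E_a$. Discs in ζ are taken in the universal cover, and $\Delta=\partial_\tau^2+\partial_\theta^2$.

Write $iF=\Phi\,\omega_\Sigma+R\,d\tau\wedge d\theta+B$. The mixed part $B$ is measured with $g_\Sigma+|d\zeta|^2$. By (1),
$$\mathcal K(h):=\frac{iF\wedge\omega}{d\tau\wedge d\theta\wedge\omega}=R+(1+o(1))e^{2\beta\tau}\Phi+O(e^{-\epsilon\tau}|B|). \tag{2}$$

We use the Narasimhan–Seshadri theorem and the following facts.

**(F1) Comparison.** Let $h$ be an instanton metric and $h'$ any metric, over a compact region Ω of the base. If $-\Delta\chi\ge2|\mathcal K(h')|$ in Ω, then $d(h,h')-\chi$ attains its maximum over $\partial\Omega$.

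Indeed, extend a top eigenvector of $h^{-1}h'$ at a point to a holomorphic section $s$ with $\nabla^hs=0$ there. At that point $i\partial\bar\partial\log(|s|^2_{h'}/|s|^2_h)\wedge\omega\ge-|\mathcal K(h')|\,d\tau\wedge d\theta\wedge\omega$. The same bound holds with the metrics exchanged. Since $i\partial\bar\partial\chi=\frac12\Delta\chi\,d\tau\wedge d\theta$, the maximum principle applies.

**(F2) Dirichlet problem** [D]. On a compact Kähler manifold with nonempty boundary, any boundary metric on a holomorphic bundle extends uniquely to a metric with zero mean curvature. Over a curve this metric is flat. Solutions at locally bounded distance from a fixed metric are precompact in $C^\infty$ in the interior [BS].

**(F3) ε-regularity** [U]. In bounded geometry, small energy on a ball of fixed radius bounds each $|\nabla^jF|^2$ at its centre, up to a constant.

**(F4) Extension in dimension one** ([S, §3], [M3, §21.3]). Suppose a Hermitian holomorphic bundle on a punctured disc has $|R|\le C\tau^{-2}$. Then it has a holomorphic frame $(s_l)$ and weights $b_l$ such that the flat metric making $(|t|^{b_l}s_l)$ orthonormal is within $O(\log\tau)$ of the given metric.

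**(F5) Hofer's lemma** [MS, Lemma 4.6.4]. Given a continuous $q\ge0$, a point $x$ and $\delta>0$, there are $x'$ within $2\delta$ of $x$ and $0<\delta'\le\delta$ such that $\delta'q(x')\ge\delta q(x)$ and $q\le2q(x')$ on the $\delta'$-ball about $x'$.

**Fibre operators.** The complex structure of the fibre $\Sigma_t$ is given by a Beltrami differential $\nu(t)$, holomorphic in $t$, with $\nu(0)=0$. Let $(U,\nabla_0)$ be a flat unitary bundle on Σ. Holomorphic structures on $U$ over $\Sigma_t$ are the operators
$$\bar\partial_t+u,\qquad \bar\partial_t=\bar\partial_0+\nu(t)\lrcorner\,\partial_0,\qquad u\in\Omega^{0,1}(\Sigma,\operatorname{End}U).$$
Over a small disc, a holomorphic bundle on the total space is given by a holomorphic family $u(\zeta)$, as one sees by solving the $\bar\partial$-equation along the horizontal discs.

Complex gauge transformations act by conjugating the operator, and we write this action as $g\cdot u$. The Chern connection is $\nabla_0+a_t(u)$, where $a_t$ is real-linear and $a_t(u)=u-u^*+O(|t||u|)$. Let $\Phi_t(u)$ be the corresponding Φ. We use a fixed high Sobolev norm along Σ unless another is specified. All objects constructed are smooth by elliptic regularity.

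## 3. Towers and approximate instantons

Let $\mathfrak g_0$ be the algebra of parallel endomorphisms of $U$. Let $V_0$ be the space of harmonic forms in $\Omega^{0,1}(\operatorname{End}U)$. These spaces carry the $L^2$ inner product.

A **tower** of length $k$ is a sum
$$z=\sum_{i=1}^kt^{a_i}\alpha_i,\qquad 0=a_0<a_1<\dots<a_k\le\beta,\quad a_i\in\mathbb Q,$$
with $\alpha_i\in V_{i-1}$ and $\mu_{i-1}(\alpha_i)=0$. Here, recursively,
$$\mathfrak g_i=\{\xi\in\mathfrak g_{i-1}:[\xi,\alpha_i]=0\},\qquad V_i=V_{i-1}\cap[\mathfrak g_{i-1},\alpha_i]^\perp,$$
and $\mu_i(u)$ is the Hermitian element of $\mathfrak g_i$ with $\langle\mu_i(u),\xi\rangle=\langle[\xi,u],u\rangle$ for all Hermitian $\xi\in\mathfrak g_i$. We allow $\alpha_i=0$.

The equation $\mu_{i-1}(\alpha_i)=0$ gives $\|[\xi,\alpha_i]\|=\|[\xi^*,\alpha_i]\|$ for $\xi\in\mathfrak g_{i-1}$. So $\mathfrak g_i$ is closed under adjoints. Its group of units $G_i$ is a product of general linear groups, has unitary subgroup $K_i$, and acts on $V_i$. The orthogonal projection $\operatorname{pr}_i$ onto $\mathfrak g_i$ preserves positivity and is a $\mathfrak g_i$-bimodule map. Put $\mathfrak m_0=\mathfrak g_0^\perp\subset\Omega^0(\operatorname{End}U)$ and $\mathfrak m_i=\mathfrak g_{i-1}\cap\mathfrak g_i^\perp$.

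**Invariant theory** [KN, Bi]. Choose homogeneous generators $p_j$ of the invariant polynomials on $V_k$, of degrees $d_j>0$. Put $I(v)=\max_j|p_j(v)|^{1/d_j}$. Every orbit closure contains a zero of $\mu_k$, and the zeros with given invariants form one $K_k$-orbit. By homogeneity,
$$|v|^2\le C\big(|\mu_k(v)|+I(v)^2\big). \tag{3}$$
The closed orbit in an orbit closure can be reached by a one-parameter subgroup.

Call $v$ *nilpotent* if $I(v)=0$. Equivalently, $v$ is *λ-positive* for some Hermitian $\lambda\in\mathfrak g_k$ with integer eigenvalues. This means that $v$ is a sum of eigenvectors of $\operatorname{ad}\lambda$ with positive eigenvalues. Conjugation by $s^\lambda$, for small $s$, makes such a $v$ arbitrarily small.

**Lemma 3.1 (slices).** *For small $t$, the maps*
$$\mathfrak m_0\times V_0\to\Omega^{0,1}(\operatorname{End}U),\quad(\eta,v)\mapsto e^\eta\cdot v,$$
$$\mathfrak m_k\times V_k\to V_{k-1},\quad(\eta,v)\mapsto e^\eta\cdot(\alpha_k+v)\qquad(k\ge1)$$
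*are biholomorphic near the origin, and equivariant under $K_0$ and $K_k$ respectively. The first depends holomorphically on $t$. If a transformation close to a unitary one carries one slice point, $v$ or $\alpha_k+v$ with $v$ small, to another, then it lies in $G_0$ or $G_k$ respectively.*

*Proof.* The derivatives at the origin, at $t=0$, are isomorphisms. For the last claim, properness of the unitary action shows that the transformation is close to $K_k$. It therefore equals $e^\eta g$, with $\eta\in\mathfrak m_k$ small and $g\in G_k$ close to $K_k$. Local injectivity gives $\eta=0$. ∎

**Lemma 3.2.** *Let $c\ge a_k$, let $n\in V_k$ be sufficiently small, and put $D=\bar\partial_t+[z+t^cn,\cdot\,]$. Write an endomorphism as $\xi=\xi_0+\dots+\xi_k+\xi'$, with $\xi_i\in\mathfrak m_i$ and $\xi'\in\mathfrak g_k$. For large τ, in $L^2$ norms,*
$$\sum_i|t|^{a_i}\|\xi_i\|+|t|^c\|[n,\xi']\|\le C\|D\xi\|.$$

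*Proof.* Give $\mathfrak m_0$ the $H^1$ norm. The map
$$(\xi_0,\dots,\xi_k,x)\mapsto\bar\partial_0\xi_0+\sum_{i\ge1}[\alpha_i,\xi_i]+x$$
is an isomorphism from $\bigoplus\mathfrak m_i\oplus V_k$ to the $L^2$ forms. Since $\mathfrak m_i$ commutes with $\alpha_1,\dots,\alpha_{i-1}$, the map $\sum t^{-a_i}D\xi_i+x$ differs from it by an operator of norm $o(1)+O(|n|)$. Finally, $D\xi'=t^c[n,\xi']\in V_k$. ∎

**Lemma 3.3.** *For large τ and small $v\in V_k$ there are complex gauge transformations $\gamma(\zeta,v)$, smooth in $(\zeta,v)$ and $K_k$-equivariant, with the following properties. Put*
$$\mathcal A(\zeta,v)=\gamma(\zeta,v)\cdot(z+t^{a_k}v),\qquad y=t^{-a_k}\big(\mathcal A(\zeta,v)-\mathcal A(\zeta,0)\big).$$

- *(a) $\gamma=\gamma_\infty(v)+O(e^{-\epsilon\tau})$ and $\gamma_\infty(0)=1$. If $k\ge1$, then $\gamma_\infty$ takes values in $G_0$.*
- *(b) $y=y_\infty(v)+O(e^{-\epsilon\tau})$ and $y_\infty(v)=v+O(|v|^2)$.*
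- *(c) $\Phi_t(\mathcal A)\in\mathfrak g_k$.*

*The exponential errors hold with all derivatives. Moreover,*
$$\Phi_t(\mathcal A)=|t|^{2a_k}\big(\mu_k(y)+O(e^{-\tau}|y|^2)\big). \tag{4}$$
*In particular, $\bar\partial_t+z$ has a flat metric which tends to the metric of $U$.*

*Proof.* We first deduce (4) from (c). Write $a=a_t(\mathcal A)=a'+a''$, where $a'=a_t(\mathcal A(\zeta,0))$. By equivariance, $a'$ commutes with $\mathfrak g_k$. Pair the curvature $d_{\nabla_0}a+a\wedge a$ with an element of $\mathfrak g_k$. The linear term vanishes by Stokes' theorem. The terms containing $a'$ vanish by cyclicity of the trace. The remaining term, with $a''=a_t(t^{a_k}y)$, is (4). Its error is a quadratic form in $y$ whose coefficients are $O(e^{-\tau})$ with all derivatives.

For $k=0$, solve $(1-\operatorname{pr}_0)\Phi_t(e^\xi\cdot v)=0$ for Hermitian $\xi\in\mathfrak m_0$. The linearization at $t=0$, $v=0$ is a nonzero multiple of $\nabla_0^*\nabla_0$, so the implicit function theorem applies. Since $v-v^*$ is closed, $\xi=O(|v|^2)$ at $t=0$. Take $\gamma=e^\xi$.

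For the inductive step, put $\alpha=\alpha_{k+1}$ and $b=a_{k+1}-a_k>0$. Let $x$ range over a bounded subset of $V_k$. From (b), (4) and $y(\zeta,0)=0$ we obtain, with all derivatives,
$$\tilde y(\zeta,x):=t^{-b}y(\zeta,t^bx)=x+O(e^{-\epsilon\tau}),$$
$$\tilde\mu(\zeta,x):=|t|^{-2a_{k+1}}\Phi_t(\mathcal A(\zeta,t^bx))=\mu_k(x)+O(e^{-\epsilon\tau}).$$
For small $v\in V_{k+1}$, set $x=e^\xi\cdot(\alpha+v)$ with $\xi\in\mathfrak m_{k+1}$ Hermitian. Require the $\mathfrak m_{k+1}$-component of $\tilde\mu(\zeta,x)$ to vanish.

In the limiting equation, at $(\xi,v)=(0,0)$, the ξ-derivative is the positive definite form $2\operatorname{Re}\langle[\xi,\alpha],[\xi',\alpha]\rangle$. The $v$-derivative vanishes because $v\perp[\mathfrak g_k,\alpha]$. So there is a unique small solution $\xi=\xi_\infty(v)+O(e^{-\epsilon\tau})$, and $\xi_\infty=O(|v|^2)$. Uniqueness gives equivariance.

Define the new transformation to be $\gamma(\zeta,t^bx)e^\xi$. Since $e^\xi$ fixes $z$, the new $\mathcal A$ is $\mathcal A(\zeta,t^bx)$. This gives (c). The new $\gamma_\infty$ is $e^{\xi_\infty}$, and the new $y$ is $\tilde y(\zeta,x)-\tilde y(\zeta,x|_{v=0})$. These give (a) and (b). ∎

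A **presentation of level $k$** of $E$, over a cover, consists of:

- a tower $z$ of length $k$;
- a holomorphic principal $G_k$-bundle $P$ over the base;
- a holomorphic section $v$ of $P\times_{G_k}V_k$;
- an isomorphism of $E$ with $P\times_{G_k}U$, equipped with the fibre operators $\bar\partial_t+z+t^{a_k}v$.

Put $\mathbf v=t^{a_k-\beta}v$. A metric κ on $P$, meaning a reduction to $K_k$, induces a metric on $E$, also written κ. Let ∇ and $R_\kappa$ be its connection and curvature on the base. Where $|v|_\kappa$ is small, define in unitary frames of $P$
$$\hat\kappa=\kappa\big(\gamma(\zeta,v)\,\cdot\,,\gamma(\zeta,v)\,\cdot\,\big).$$
Equivariance makes this well defined, and $d(\kappa,\hat\kappa)\le C(|v|+e^{-\epsilon\tau})$.

**Lemma 3.4 (lifting).** *With constants depending only on the tower and on ω,*
$$|\mathcal K(\hat\kappa)|\le C\Big(|R_\kappa+\mu_k(\mathbf v)|+(|v|+o(1))\big(|R_\kappa|+|\mathbf v|^2\big)+|\nabla v|^2+e^{-\epsilon\tau}\Big). \tag{5}$$

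*Proof.* Conjugate by γ to work in unitary frames for $\hat\kappa$. By (b) and (4),
$$e^{2\beta\tau}\Phi=\mu_k(\mathbf v)+O\big((|v|+e^{-\epsilon\tau})|\mathbf v|^2\big). \tag{6}$$
Along a horizontal disc the curvature is conjugate to $F_\kappa+\bar\partial(H^{-1}\partial_\kappa H)$, where $H=\gamma^*\gamma$. Apply the chain rule to the equivariant function $H(\zeta,v)$. Since $v$ is holomorphic, its only second derivatives that occur are multiples of $[R_\kappa,v]$ and its conjugate. Hence
$$R=R_\kappa+O\big((|v|+e^{-\epsilon\tau})|R_\kappa|+|\nabla v|^2+e^{-\epsilon\tau}\big). \tag{7}$$
The mixed curvature consists of horizontal covariant derivatives of $a_t(\mathcal A)$, and fibre covariant derivatives of $(\nabla_{\bar\zeta}\gamma)\gamma^{-1}$ and its adjoint. When $k\ge1$, $\gamma_\infty$ is parallel along Σ and $\mathcal A=O(e^{-\epsilon\tau})$. Therefore
$$|B|\le C(|\nabla v|+e^{-\epsilon\tau}),\qquad\text{and}\qquad |B|\le Ce^{-\epsilon\tau}(1+|\nabla v|)\ \text{ if }k\ge1. \tag{8}$$
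Substitute these estimates in (2). ∎

## 4. The normal form of a good filtration

A *flat model* is a flat $K_0$-bundle on the base, together with a bounded holomorphic section $u$ of the associated bundle with fibre $\Omega^{0,1}(\operatorname{End}U)$. In a parallel frame, $u=\sum_{c\ge0}t^cu_c$, with exponents in finitely many cosets of $\frac1N\mathbb Z$.

A flat model defines a filtered extension. To see this, take $N=1$ for ease of notation. Decompose $U=\bigoplus_{-1<b\le0}U_b$ under the monodromy so that $t^{-b}U_b$ is single-valued. In this single-valued frame the blocks of $u$ become $t^{b'-b}u_{b'b}$. They are holomorphic at $t=0$ and vanish there if $b'>b$. We obtain a holomorphic bundle $\mathcal P_0E$ with a weighted flag on Σ. The metric of the model is adapted, and $\operatorname{Gr}E=(U,\bar\partial_0+u_0)$.

The frames $t^{b_l}s_l$ have similar expansions, whose constant terms form a frame of $U$. Consequently $\mathcal E_a$ is the sheaf of finite sums $\sum_{0\le c<a}t^cf_c$, with $f_c$ smooth local sections of $U$, which are killed by $\bar\partial_t+u$ modulo $t^a$.

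Conversely, suppose $\operatorname{Gr}E$ is semistable of degree zero. Trivialize $\mathcal P_0E$ along the horizontal discs and split its flag smoothly. Let $U_b$ be the flat bundle associated with a Jordan–Hölder filtration of the corresponding graded piece. Reversing the calculation gives a flat model. Its $u_0$ is λ-positive for some λ commuting with the monodromy, and can be made arbitrarily small.

A **normal form** is a presentation with $a_k=\beta$, together with a flat metric on $P$ for which $v$ is bounded and its limit $v_\infty$ is nilpotent.

**Lemma 4.1.** *Suppose a good filtered extension has a presentation, with a flat metric, in which the fibre operator is*
$$\bar\partial_t+z+t^c\big(n+O(e^{-\epsilon\tau})\big),\qquad a_k\le c<\beta,$$
*and $n\in V_k$ is nilpotent. Then $n=0$.*

*Proof.* Choose $a\in(c,\beta]$ so close to $c$ that the error vanishes modulo $t^a$. After a constant change of frame, $n$ is small and λ-positive. Let $U^j$ be the sum of the eigenbundles of λ with eigenvalue at least $j$. Each $U^j$ defines a degree zero subbundle of $\mathcal E_a$.

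By goodness, this subbundle is the image of an idempotent $\xi=\sum t^e\xi^{(e)}$ with $D\xi=O(|t|^a)$. By Lemma 3.2, the constant term $\xi^{(0)}$ lies in $\mathfrak g_k$ and commutes with $n$. It is a projection onto $U^j$. Since $n$ maps $U^{j-1}$ into forms with values in $U^j$, we have $ns=\xi^{(0)}ns=n\xi^{(0)}s$ for $s\in U^{j-1}$. So if $n$ vanishes on $U^j$, it vanishes on $U^{j-1}$. Descending induction gives $n=0$. ∎

**Proposition 4.2.** *A filtered extension is good if and only if, on some cover, it is defined by a normal form. The normal form can then be chosen with $v_\infty$ λ-positive, for some λ commuting with the monodromy.*

*Proof. A normal form is good.* The bundle $\operatorname{Gr}E$ is $U$ if $\beta>0$, and is an iterated extension of flat unitary bundles if $\beta=0$. In both cases it is semistable of degree zero.

Let $0<a\le\beta$. Modulo $t^a$ the operator is $\bar\partial_t+z'$, where $z'$ is the tower, of length $j$ say, formed by the terms with $a_i<a$. Let $\mathcal S\subset\mathcal E_a$ be a degree zero subbundle with reduction $S_0$. Smoothly, it is the graph of a map $S_0\to S_0^\perp$ which is a finite sum of positive powers of $t$. Evaluating at $t=e^{-\zeta}$ gives smooth degree zero subbundles $S_\zeta\to S_0$. They are preserved by $\bar\partial_t+z'$ up to $O(|t|^a)$.

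Let $\Pi_\zeta$ be the orthogonal projection onto $S_\zeta$ for the flat metric of Lemma 3.3, and let $D=\bar\partial_t+[z',\cdot\,]$. Since the degree is zero, the Chern–Weil formula gives
$$\|\Pi_\zeta D\Pi_\zeta\|=\|(1-\Pi_\zeta)D\Pi_\zeta\|=O(|t|^a).$$
By Lemma 3.2 with $n=0$, the limit of $\Pi_\zeta$ lies in $\mathfrak g_j$. Its kernel $S_0^\perp$ is therefore preserved by $\bar\partial_t+z'$. By Nakayama's lemma it defines a complement to $\mathcal S$.

*A good extension has a normal form.* We construct successive presentations with flat metrics. In each, $v_\infty$ is λ-positive for some λ commuting with the monodromy $M$.

For level zero, apply Lemma 3.1 to the flat model above. Slice coordinates preserve positivity. Indeed, they commute with $s^\lambda$ for $|s|=1$, hence for $0<|s|\le1$ by holomorphy, and we let $s\to0$. They also commute with $M$. The resulting change of frame is bounded, so it preserves the filtered extension.

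Suppose we have reached level $k$ with $a_k<\beta$. Lemma 4.1 gives $v_\infty=0$. Let $b\in(0,\infty]$ be the leading exponent of $v$. Put
$$a=\min(a_k+b,\beta),\qquad x=t^{a_k-a}v\longrightarrow x_\infty .$$
If $a<\beta$, then $x_\infty\ne0$, so it is not nilpotent by Lemma 4.1. Some single-valued function $p_j(v)$ then has leading exponent $d_jb$. Thus $a$ is rational in every case. Pass to a cover on which $x$ is single-valued, so that $M$ fixes $x_\infty$.

Apply invariant theory to the centralizer $G_k^M$ acting on $V_k^M$. The orbit closure of $x_\infty$ contains a point α with $\mu_k(\alpha)\perp\mathfrak g_k^M$. By equivariance $\mu_k(\alpha)\in\mathfrak g_k^M$, so $\mu_k(\alpha)=0$. After moving $x_\infty$ by $G_k^M$, a one-parameter subgroup of $G_k^M$ fixing α carries $x_\infty$ to α. Conjugating within the stabilizer of α makes its generator λ Hermitian. So, after a constant change of frame, $x_\infty-\alpha$ is λ-positive and as small as we wish. Lemma 3.1 now gives the next presentation, with $\alpha_{k+1}=\alpha$ and $a_{k+1}=a$.

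It remains to prove termination. Suppose $a<\beta$ and $\mathfrak g_{k+1}=\mathfrak g_k$. Then α is nonzero and $G_k$-invariant. The function $\langle v,\alpha\rangle\sim|\alpha|^2t^b$ is single-valued, so $Nb\in\mathbb Z$. No new cover is needed, and $a\ge a_k+1/N$. The dimension of $\mathfrak g_k$ can drop only finitely often, so we reach β in finitely many steps. ∎

In genus one, $V_k=\mathfrak g_k\otimes H^{0,1}(\Sigma)$ and the zeros of $\mu_k$ are the normal matrices. Towers are then diagonal, and one recovers the diagonal polar parts of [M1].

## 5. Every finite-energy instanton has a normal form

Let $h$ be a finite-energy instanton metric on the end. Say that $h$ is *asymptotic* to a presentation if there is a smooth metric κ on $P$ with
$$d(h,\kappa)\to0,\qquad|v|_\kappa\to0 \tag{9}$$
uniformly as $\tau\to\infty$. No bound on derivatives of κ is required.

**Proposition 5.1.** *The fibre connections $A_\zeta$ converge modulo gauge to a flat connection $(U,\nabla_0)$, and $h$ is asymptotic to a presentation of level zero.*

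*Proof.* By (F3), $F$ and its covariant derivatives tend to zero. So the $A_\zeta$ are precompact modulo gauge, with flat limit points. The fibre Sobolev norm $\|B\|$ bounds the speed of $\zeta\mapsto[A_\zeta]$, and (F3) gives $\int\|B\|^2d\tau\,d\theta<\infty$. Hence there are circles $\tau=T_j\to\infty$ whose images shrink to a point $[A']$.

Suppose $(U,\nabla_0)$ is a different limit point. Take a small closed ball about it in the space of connections modulo gauge, not containing $[A']$. For $A$ in this ball and $t$ small, Lemma 3.1 gives $v\in V_0$, well defined up to $G_0$. Thus $p=(p_j(v))$ is well defined. Along our family it is holomorphic in ζ, and $|dp|\le C(\|B\|+e^{-\tau})$.

If $A$ is flat, $t=0$ and $p=0$, then $v$ is nilpotent. So $(U,\bar\partial_0+v)$ has a filtration with graded bundle $(U,\bar\partial_0)$. Being polystable, it is isomorphic to that bundle, and $A$ is gauge equivalent to $\nabla_0$. By compactness, $|p|\ge c_0>0$ whenever τ is large and $A_\zeta$ lies on the boundary of the ball.

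Choose $\zeta_j\to\infty$ with $[A_{\zeta_j}]\to[\nabla_0]$. Let $\Omega_j$ be the component containing $\zeta_j$ of the preimage of the open ball. It lies between two of our circles, so it is relatively compact and escapes to infinity. We have $p(\zeta_j)\to0$ and $|p|\ge c_0$ on $\partial\Omega_j$. Lelong's area inequality bounds $\int_{\Omega_j}|dp|^2$ below by a positive constant. This contradicts the integrability of $\|B\|^2+e^{-2\tau}$, and proves convergence.

Now let $(U,\nabla_0)$ denote the limit. Consider nearly unitary isomorphisms $(U,\bar\partial_t+v)\to E|_{\Sigma_t}$ with $v\in V_0$ small. By Lemma 3.1 they exist, can be chosen locally holomorphic in ζ, and differ by elements of $G_0$. They define $P$ and $v$. Define κ by applying $\operatorname{pr}_0$ to the Gram matrix of $h$. In suitable frames the Gram matrix tends to $1$ and $v$ tends to $0$. This gives (9). ∎

For the next three lemmas, fix a presentation of level $k$ satisfying (9), and write $\mu=\mu_k$.

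**Lemma 5.2.** *Let $\Omega\subset\{T\le\tau\le8T\}$ be a disc or a cylinder segment of τ-width $\ell$. Suppose $|\mathbf v|_\kappa\le m$ on $\partial\Omega$. Let $\kappa'$ agree with κ on $\partial\Omega$ and solve*
$$R_{\kappa'}+s\,\mu_{\kappa'}(\mathbf v)=0,\qquad s\in\{0,1\}.$$
*Then, uniformly as $T\to\infty$,*
$$d(\kappa,\kappa')\le o(1)+C(1-s+o(1))\,m^2\ell^2\quad\text{on }\Omega.$$

*Proof.* With all norms taken in $\kappa'$, Bochner's formula gives
$$\Delta|\mathbf v|^2=2|\nabla\mathbf v|^2+2s|\mu(\mathbf v)|^2,\qquad\Delta|v|^2\ge2|\nabla v|^2. \tag{10}$$
So $|\mathbf v|\le m$ and $|v|=o(1)$ throughout Ω. In particular $\hat\kappa'$ is defined, and (5) gives
$$|\mathcal K(\hat\kappa')|\le C\big((1-s+o(1))m^2+e^{-\epsilon T}+|\nabla v|^2\big).$$
Choose a quadratic polynomial $q(\tau)$ with $-\Delta q=1$ and $0\le q\le\ell^2$ on Ω. Apply (F1) with
$$\chi=C'\big((1-s+o(1))m^2+e^{-\epsilon T}\big)q+C'\big(\max\nolimits_\Omega|v|^2-|v|^2\big).$$
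Over $\partial\Omega$ we have $d(h,\hat\kappa')=o(1)$ by (9). Also $\ell^2e^{-\epsilon T}\to0$. Since $d(h,\kappa)$ and $d(\kappa',\hat\kappa')$ are $o(1)$ on Ω, the estimate follows. ∎

**Lemma 5.3.** *Suppose $\tau_j=\operatorname{Re}\zeta_j\to\infty$, $m_j\tau_j\to\infty$ and $L_j\to\infty$. If $|\mathbf v|_\kappa\le m_j$ on the disc $D(\zeta_j,L_j/m_j)$, then $|\mu_\kappa(\mathbf v)|(\zeta_j)=o(m_j^2)$.*

*Proof.* Rescale by $\zeta=\zeta_j+x/m_j$, and put $f_j=m_j^{-2}|\mathbf v|_\kappa^2$ and $g_j=m_j^{-2}|\mu_\kappa(\mathbf v)|$. Fix any disc in the $x$-plane of a small radius ρ, where ρ depends only on the representation $V_k$. For large $j$ it lies in $\{\tau_j/2\le\tau\le2\tau_j\}$.

On this disc, (F2) gives a flat metric with the boundary values of κ. In a flat unitary frame, $\mathbf v/m_j$ is a holomorphic function of norm at most $1$. After scaling to the unit disc, the equation of Lemma 5.2 with $s=1$ has a zeroth-order term of size $O(\rho^2)$. The linearization of the curvature term is the Dirichlet Laplacian. The implicit function theorem gives a solution $\kappa'$ with the same boundary values, uniformly close to the flat metric in $W^{2,4}$.

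Let $f_j',g_j'$ be the corresponding functions for $\kappa'$. They are uniformly Lipschitz on the concentric disc of radius $\rho/2$. They satisfy $\Delta_xf_j'\ge2(g_j')^2$ by (10). By Lemma 5.2 they differ from $f_j,g_j$ by $o(1)$.

The smaller discs cover the plane. So every subsequence has a further subsequence along which $f_j,g_j$ converge locally uniformly to continuous functions on ℂ, with
$$0\le f\le1,\qquad\Delta f\ge2g^2.$$
A bounded subharmonic function on ℂ is constant. Hence $g=0$. ∎

**Lemma 5.4 (main estimate).** *Let $\varpi(\tau)$ be either $1/\tau$, or $e^{c\tau}$ with $c\ge0$. If $I(\mathbf v)=O(\varpi)$, then $|\mathbf v|_\kappa=O(\varpi)$. In the exponential case, also $\mu_\kappa(\mathbf v)=o(\varpi^2)$.*

*Proof.* Suppose $|\mathbf v|/\varpi$ takes values $N_j\to\infty$. Apply (F5) to $|\mathbf v|$ at these points, with radius $N_j^{-1/2}/\varpi$. Over this distance ϖ changes by a factor $1+o(1)$. We obtain points $\zeta_j$ satisfying the hypotheses of Lemma 5.3 with $m_j=2|\mathbf v(\zeta_j)|$, and $m_j/\varpi(\tau_j)\to\infty$. At these points $|\mu(\mathbf v)|+I(\mathbf v)^2=o(|\mathbf v|^2)$. This contradicts (3).

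For the last claim, apply Lemma 5.3 along any sequence with $m_j=C\varpi(\tau_j)$. Use discs of radius $1$ if $c>0$, and of radius $\tau_j/2$ if $c=0$. ∎

**Proposition 5.5.** *The metric $h$ is adapted to a good filtered extension.*

*Proof. Step 1: raising the level.* Suppose (9) holds at level $k$ and $a_k<\beta$. The functions $p_j(v)$ are holomorphic and tend to zero, so they extend across $t=0$. Hence $I(v)\asymp e^{-b\tau}$ for a positive rational $b$, or $I(v)\equiv0$, in which case we put $b=\infty$.

Let $a=\min(a_k+b,\beta)$ and $x=t^{a_k-a}v$. Lemma 5.4, with $c=\beta-a$, shows that $x$ is bounded and $\mu(x)\to0$. The invariants of $x$ converge. Therefore, in unitary frames, $x$ approaches a single orbit $K_k\alpha$ with $\mu(\alpha)=0$.

Extend the tower by $t^a\alpha$. By Lemma 3.1, the nearly unitary frames in which $x=\alpha+v'$, with $v'\in V_{k+1}$ small, define a holomorphic reduction of $P$ to $G_{k+1}$. Define its metric by applying $\operatorname{pr}_{k+1}$ to the Gram matrix of κ. Then (9) holds at level $k+1$.

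If $a<\beta$, then $I(\alpha)\ne0$. The termination argument of Proposition 4.2 therefore applies, and we reach $a_k=\beta$.

*Step 2: a flat metric on $P$.* Now $\mathbf v=v$, and $I(v)$ decays exponentially. Lemma 5.4 gives $|v|_\kappa\le C/\tau$. Let $\kappa_j$ be the flat metric on $\{2^j\le\tau\le2^{j+3}\}$ with the boundary values of κ. Lemma 5.2 with $s=0$ gives $d(\kappa,\kappa_j)\le C$.

On the universal cover of an overlap, take a flat unitary frame for one of these metrics. Any other has Gram matrix $g^*g$, with $g$ and $g^{-1}$ bounded and holomorphic. By Cauchy's estimates, its derivatives of order $m$ are $O(\tau^{-m})$ at distance comparable to τ from the edges. Patch the $\kappa_j$ with a partition of unity in $\log\tau$. The result is at bounded distance from κ and has curvature $O(\tau^{-2})$.

Apply (F4) to each general linear factor of $G_k$. We get a flat metric $\kappa_\flat$ on $P$ with $d(h,\kappa_\flat)=O(\log\tau)$. Thus $|v|_{\kappa_\flat}=O(\tau^C)$. The expansion of $v$ can therefore have no negative exponents, so $v$ is bounded. Its invariants tend to zero, so $v_\infty$ is nilpotent. This is a normal form to which $h$ is adapted.

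*Step 3: descent.* The filtration is determined by $h$, so it is invariant under deck transformations. The deck group of the cover of $Y$ fixes Σ pointwise. Choose local compatible frames consisting of eigenvectors, and multiply them by powers of $t^{1/N}$ to make them invariant. This gives a filtered extension on $Y$, which is Γ-invariant because $h$ is. It is good by Proposition 4.2. ∎

## 6. Existence on an end and energy decay

**Proposition 6.1.** *A good filtered extension has a Γ-invariant adapted instanton metric for large τ. Every adapted instanton metric has finite energy and satisfies the energy estimates of Theorem A(1).*

*Proof.* Take the normal form of Proposition 4.2, with flat metric $\kappa_\flat$. Put $\kappa=\kappa_\flat(\tau^{-\lambda}\cdot,\tau^{-\lambda}\cdot)$. Since $v_\infty$ is λ-positive and $v-v_\infty$ decays exponentially,
$$|v|_\kappa=O(\tau^{-1}),\qquad|\nabla v|+|R_\kappa|=O(\tau^{-2}).$$
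The metric $h_0=\hat\kappa$ is within $O(\log\tau)$ of $\kappa_\flat$. By (5), $\mathcal K(h_0)=O(\tau^{-2})$.

*Existence.* By (F2), solve the Dirichlet problem on $\{T_0\le\tau\le T\}$ in the cover. Use $h_0$ at $\tau=T$. At $\tau=T_0$, use a fixed metric pulled back from the end. Since $-\Delta\log\tau=\tau^{-2}$, (F1) shows that the solutions $h_T$ satisfy $d(h_T,h_0)\le C\log\tau$. So a subsequence converges to an adapted instanton metric.

A deck translate of $h_T$ agrees with $h_T$ at $T_0$ and is within $O(\log T)$ of it at $T$. By (F1), their distance is at most $C(\tau-T_0)\log T/(T-T_0)$. Hence the limit descends to the end.

*Energy.* Let $h$ be any adapted instanton metric. Apply (F1) with $\chi=C\log\tau+\delta\tau$ and let $\delta\to0$. This gives $h=h_0e^\sigma$ with $|\sigma|\le C\log\tau$.

Let $e\,d\tau\,d\theta$ and $e_0\,d\tau\,d\theta$ be the push-forwards to the base of the energy measures of $h$ and $h_0$. By (6)–(8),
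$$e_0=O(e^{-\epsilon\tau})\ \text{ if }\beta>0,\qquad e_0=O(\tau^{-4})\ \text{ if }\beta=0.$$
Let $F_s$ be the curvature of $h_0e^{s\sigma}$. Then $\frac d{ds}\operatorname{tr}F_s^2=2\bar\partial\partial\operatorname{tr}(\sigma F_s)$. For a compactly supported function χ on the base, integration by parts gives
$$\Big|\int\chi\,(\operatorname{tr}F_1^2-\operatorname{tr}F_0^2)\Big|\le C\int|\Delta\chi|\sup_s\Big|\int_{\Sigma_t}i\operatorname{tr}(\sigma F_s)\Big|\,d\tau\,d\theta .$$
The fibre integral is nondecreasing in $s$, since its derivative is $\|\bar\partial\sigma\|^2$. It is therefore bounded by its values at $s=0,1$, hence by $C(\log\tau)\,e^{-\beta\tau}(\sqrt e+\sqrt{e_0})$.

For the instanton, $\operatorname{tr}F_1^2$ is the energy measure. Take $\chi=\phi^4$, where $0\le\phi\le1$ and $|\nabla^j\phi|\le C\ell^{-j}$ for $j=1,2$. Then $|\Delta\chi|\le C\ell^{-2}\phi^2$. Absorbing the term containing $\sqrt e$ gives
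$$\int\phi^4e\le C\int_{\operatorname{supp}\phi}\big(e_0+\ell^{-4}e^{-2\beta\tau}\log^2\tau\big). \tag{11}$$
If $\beta>0$, use $\ell=1$ and sum over unit segments. If $\beta=0$, use $\ell\asymp T$ on $[T,2T]$ and sum dyadically. ∎

Propositions 5.1, 5.5 and 6.1 prove Theorem A(1).

**Proof of Theorem B.** A faithful representation reduces us to a unitary group. Put $f(w)=\int_{\Sigma\times\{w\}}|F|^2$. For a disc of radius $L\ll r$ centred at a point with $|w|\asymp r$, inequality (11) reads
$$\int_{D_L}f\le C\big(L^2r^{-2-\epsilon}+L^{-2}(\log\log r)^2\big). \tag{12}$$
On the product, the Hodge Laplacian is the sum of the nonnegative fibrewise Hodge Laplacian, the rough Laplacian in $w$, and a term algebraic and linear in $F$. Since $F$ is harmonic,
$$\Delta_wf\ge-C\int_\Sigma|F|^3. \tag{13}$$

Fix $0<\delta<\min(\epsilon/6,1/4)$. Suppose $f(w_0)^{1/4}\ge r^{-1/2-\delta}$, with $r=|w_0|$ arbitrarily large. By (F5) there is a point $w_1$, with $|w_1|\asymp r$, such that $m=f(w_1)^{1/4}\ge r^{-1/2-\delta}$ and $f\le16m^4$ on $D(w_1,1/m)$.

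Since $m$ is small, (F3) and (13) give $\Delta_wf\ge-Cm^6$ on $D(w_1,1/2m)$. The mean value inequality on a disc of radius $c/m$, with $c$ small, shows that this disc has energy at least $c'm^2$. Now use (12) with $L=r^\delta/m$. Its second term is $o(m^2)$, so $m^4\le Cr^{-2-\epsilon+2\delta}$. This contradicts $m^4\ge r^{-2-4\delta}$.

Hence $f=O(r^{-2-4\delta})$, and (F3) gives $|F|=O(r^{-1-2\delta})$. ∎

## 7. Stability and the correspondence

Let $E$ be a good filtered bundle on $X$. Let $h$ be an adapted metric which is an instanton metric outside a compact set. For a saturated subsheaf $S$ with orthogonal projection Π, the analytic degree is
$$2\pi\deg_hS=\int_Xi\operatorname{tr}(\Pi F)\wedge\omega-\int_X|\bar\partial\Pi|^2\ \in[-\infty,\infty). \tag{14}$$
By Chern–Weil, this is the integral of $iF_{\det S}\wedge\omega$ for the induced metric.

**Lemma 7.1.** *If $\deg_hS$ is finite, then $S$ is admissible. If $S$ is admissible, then $\deg_hS=\deg S$.*

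*Proof.* By Propositions 6.1 and 5.1, the fibre connections converge to a flat bundle $U$ at each end. Put $r=\operatorname{rk}S$ and $L=\det S$. The inclusion $\varphi:L\to\bigwedge^rE$ has only isolated zeros.

Suppose $L$ has fibre degree zero, and give each $L_t$ a flat metric. Along any sequence $t\to0$, the normalized sections $\varphi_t$ subconverge to a nonzero holomorphic map $L_\infty\to\bigwedge^rU$ of flat unitary bundles. Such a map is parallel. This has two consequences.

- (i) The oscillation of $\log|\varphi|$ on a fibre tends to zero.
- (ii) There are only finitely many possible $L_\infty$. The set of limit points is connected, so $L_t$ converges.

By (ii) and Riemann's extension theorem, the section of the relative Jacobian defined by $L$ extends across $t=0$. Line bundles on a punctured disc are trivial, so $L$ extends to a line bundle $L_0$ on $Y$. Give $L_0$ a smooth fibrewise flat metric, and let $\psi(\zeta)$ be the fibre average of $\log|\varphi|^2$ with respect to ω.

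Now assume $\deg_hS$ is finite. Chern–Weil on a general fibre, together with $\Phi\to0$, shows that the fibre degree is at most zero. If it were negative, almost every distant fibre would contribute a definite amount to $\int|\bar\partial\Pi|^2$, and this integral would diverge. So the fibre degree is zero and the preceding discussion applies.

Since ω is closed, integration over the fibres commutes with $\partial\bar\partial$. Thus $\Delta\psi$ is a positive measure $m$ of finite mass, plus $O(e^{-\tau})$. The potential $\frac1{2\pi}\int\log|1-t'/t|\,dm(t')$ is at most $C\tau$, and the error term has a bounded potential. What remains of ψ is harmonic, so it is the real part of a holomorphic function plus a multiple of τ.

After multiplying φ by a nowhere zero holomorphic function on the punctured disc, we therefore have $\psi\le C\tau$. By (i), φ has polynomial growth and is meromorphic. Since $S$ is the kernel of exterior multiplication by φ, it extends. So $S$ is admissible.

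Conversely, let $S$ be admissible. Let $g$ be the logarithm of the ratio between the metric induced by $h$ on $L$ and a metric defining $\deg L$. Near a general point of Σ, adaptedness gives $g=o(\tau)$. By (i), this holds on whole fibres. Use cutoffs $\chi_T=\chi(\tau/T)$ increasing to $1$. The two cut-off degree integrals differ by a constant multiple of
$$\int g\;i\partial\bar\partial\chi_T\wedge\omega=o(T)\cdot O(T^{-2})\cdot O(T)=o(1).$$
The isolated zeros of φ contribute nothing, because they have codimension two. Monotone convergence in (14) gives $\deg_hS=\deg S$. ∎

We use the following theorem, in which $\Delta_X$ has the sign of $\sum\partial_i^2$.

**Theorem** (Mochizuki [M2, Assumption 2.1 and Theorem 2.5]). *Let $X$ be a connected Kähler manifold on which bounded subharmonic functions are harmonic. Let $\rho>0$ be integrable. Suppose every bounded $f\ge0$ with $\Delta_Xf\ge-b\rho$ satisfies $\sup f\le C(b)(1+\int f\rho)$. Let $h_0$ have mean curvature $O(\rho)$, and suppose every nonzero proper saturated subsheaf has smaller analytic slope than $E$. Then there is a metric $h$, at bounded distance from $h_0$, with $\det h=\det h_0$ and vanishing trace-free mean curvature.*

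Our $X$ satisfies these hypotheses. Take $\rho=\Delta_Xe^{-\tau}$ on the ends and extend it positively. It is integrable. For $f$ as in the statement, $f+be^{-\tau}$ is subharmonic on the ends. The function τ is harmonic there. Subtracting $\delta\tau$ and letting $\delta\to0$ bounds $f+be^{-\tau}$ by its supremum on a fixed compact set. There the local mean value inequality applies. The same argument shows that a subharmonic function on $X$ which is $o(\tau)$ attains its maximum, and so is constant.

**Proof of Theorem A(2).**

*The map is well defined.* A finite-energy instanton gives a good filtered bundle by part (1). By Lemma 7.1 and (14), $\deg E=0$ and $\deg S\le0$ for admissible $S$. Equality forces Π to be parallel. So an irreducible instanton gives a stable bundle.

*Injectivity.* Let $h,h'$ be instanton metrics adapted to the same filtered bundle, and put $s=h^{-1}h'$. The function $\log\operatorname{tr}s$ is subharmonic and $o(\tau)$, hence constant. Since $\Delta_X\operatorname{tr}s$ is a positive multiple of $|(\bar\partial s)s^{-1/2}|^2$, the self-adjoint endomorphism $s$ is parallel. Then $s^{1/2}$ is a unitary isomorphism between the two instantons.

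*Surjectivity.* Let $E$ be stable, good and of degree zero. Extend the metrics of Proposition 6.1 to a metric $h_0$ on $X$. Its mean curvature has compact support. By Lemma 7.1, $\deg_{h_0}E=0$, and every nonzero proper saturated subsheaf has negative analytic degree. Mochizuki's theorem gives an adapted metric whose mean curvature is a compactly supported scalar function of integral zero.

Such a function is the Laplacian of a bounded function. To see this, solve the Neumann problem on an exhaustion $\{\tau\le T\}$, normalized to have mean zero on a fixed compact core. The Poincaré inequality on the core bounds the Dirichlet energy, and hence the solution on compact sets. The maximum principle bounds it on the ends. Pass to a limit.

A bounded conformal change therefore gives an adapted instanton metric. It has finite energy by Proposition 6.1. A nonzero proper parallel subbundle would have analytic degree zero, contradicting stability by Lemma 7.1. So the instanton is irreducible. ∎

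**Proof of Corollary C.** The flat case is $T^2\times\mathbb C$. By Chen and Chen [CC, Theorem 1.4 and §4], every other ALG gravitational instanton arises, after hyperkähler rotation, from their extension of Hein's construction [H]. It is the complement of a fibre of finite monodromy in a rational elliptic surface. Its end is therefore $Y^*/\Gamma$, with $Y$ a smooth elliptic fibration. On the end,
$$\omega=\omega_{\rm sf}+i\partial\bar\partial\phi,\qquad|\nabla^j(i\partial\bar\partial\phi)|=O(r^{-j-\delta})\quad(j\ge0),$$
where $\omega_{\rm sf}$ is semi-flat and $\delta>0$. In the flat coordinates given by the period lattice,
$$\omega_{\rm sf}=\omega_\Sigma+(c+o(1))e^{2\beta\tau}d\tau\wedge d\theta,$$
with β a positive integer and $r\asymp e^{\beta\tau}$.

The restriction of $i\partial\bar\partial\phi$ to a fibre has mean zero, and its fibre derivatives of order $j$ are $O(r^{-j})$. By the Poincaré inequality on the torus, it decays faster than every power of $r$. By interpolation and fibrewise elliptic estimates, so does φ minus its fibre average, with all derivatives. Hence the mixed part of ω decays faster than every power of $r$, and (1) holds. ∎
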